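\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Fix}{\operatorname{Fix}}

\title{Joint displacement and mean payoff in CAT(0) spaces: or, how to certify that there is no fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the problem of finding a point that is moved as little as possible by a finite set of isometries. For automorphisms of a Euclidean building, or of a finite dimensional CAT(0) cube complex, we show that its value is comparable to the translation length of a product of boundedly many of them. The constants do not depend on the set. This answers a question of Breuillard and Fujiwara. We also show that finitely many automorphisms of a piecewise Euclidean CAT(0) complex with finitely many shapes either share a fixed point or have a hyperbolic product of bounded length. This proves, for these complexes and in every dimension, the fixed point conjectures of Norin--Osajda--Przytycki and Haettel--Osajda, as well as the conjecture of Marquis on buildings. The proof treats the escape rate as the mean payoff of a Shapley operator, whose super-eigenvectors allow an induction on the rank of the space.
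\end{abstract}
\maketitle

\section{Introduction}
\subsection{The joint displacement problem}
Let $S$ be a finite non-empty set of isometries of a metric space $(X,d)$. Its \emph{joint minimal displacement} is
\begin{equation}\label{e-L}
L(S):=\inf_{x\in X}L(S,x),\qquad\text{where }L(S,x):=\max_{s\in S}d(x,sx).
\end{equation}
This number measures how far $S$ is from having a common fixed point. Any point of $X$ gives an upper bound for it. Lower bounds come from products. Let $S^n$ be the set of products of $n$ elements of $S$, inverses not being allowed, and put
\[
\ell(S):=\lim_{n\to\infty}\frac{L(S^n,x)}{n},\qquad
\tau(g):=\lim_{n\to\infty}\frac{d(x,g^nx)}{n},\qquad
\lambda_N(S):=\max_{1\le n\le N}\max_{g\in S^n}\frac{\tau(g)}{n}.
\]
The limits exist by subadditivity and do not depend on $x$. The triangle inequality gives the weak duality relations $\lambda_N(S)\le\ell(S)\le L(S)$.

Breuillard and Fujiwara~\cite{BF} studied these quantities as geometric counterparts of the joint spectral radius. A reverse estimate
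\begin{equation}\label{e-bochi}
\lambda_N(S)\ge c\,L(S),
\end{equation}
with $N$ and $c>0$ independent of $S$, is called a \emph{Bochi-type inequality}, after~\cite{Bochi}. The equality $\sup_N\lambda_N(S)=\ell(S)$ is the \emph{Berger--Wang identity}, after~\cite{BW}. Using linear algebra, Breuillard and Fujiwara obtained a Bochi-type inequality for algebraic groups acting on Bruhat--Tits buildings. They asked whether it extends to arbitrary Euclidean buildings; see also~\cite{SST}.

The qualitative form of the question has its own history. An isometry is \emph{elliptic} if it fixes a point. Must a finitely generated group of elliptic isometries fix a point? Marquis~\cite{Marquis} conjectured a statement of this kind for all buildings of finite rank. Norin, Osajda and Przytycki~\cite{NOP} conjectured it for torsion groups acting on finite dimensional CAT(0) complexes. Haettel and Osajda~\cite{HO} extended the conjecture to all groups of elliptic automorphisms.

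Both finite dimension and some polyhedral structure are needed. Infinite Burnside groups can act without a fixed point on infinite dimensional CAT(0) cube complexes~\cite{Osajda}. Moreover, $\R^4$ has finitely generated groups of elliptic isometries with no common fixed point, see~\cite{BF}.

\subsection{Results}
Our central result, Theorem~\ref{th-main}, holds in every complete CAT(0) space of dimension at most $r$. Given $k$, it provides a product $g$ of at most $N(r,k)$ elements of $S$, and a point $x$, such that $x,gx,\dots,g^kx$ are almost aligned and $d(x,gx)\ge L(S)$. The space need not be locally compact, the action need not be proper, and $N$ does not depend on the cardinality of $S$.

In a polyhedral space, such a product certifies that there is no fixed point. We deduce the inequality~\eqref{e-bochi} and the Berger--Wang identity for automorphisms of all complete Euclidean buildings, discrete or not (Theorem~\ref{th-building}). We also deduce~\eqref{e-bochi} for CAT(0) cube complexes, with constants depending only on the dimension (Theorem~\ref{th-cube}). For piecewise Euclidean CAT(0) complexes with finitely many shapes, we show that $S$ has a common fixed point as soon as its products of length at most $N$ are elliptic, where $N$ depends only on the shapes (Theorem~\ref{th-shapes}). The conjecture of Marquis follows, and so do the other two conjectures for this class of complexes (Corollary~\ref{cor-elliptic}).

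The main step is Theorem~\ref{th-zero}: if a complete CAT(0) space does not contain approximate flats of arbitrarily large dimension, then $\ell(S)=0$ implies $L(S)=0$.

\subsection{Related work, and discussion}
We follow the scheme by which Akian, Gaubert, Qi and Saadi~\cite{AGQS} solved tropical linear regression. They attach a Shapley operator to a min-max distance problem, identify the value through the mean payoff, and use the Collatz--Wielandt formula to obtain an optimal center from a super-eigenvector. Optimality is then certified by a few witnesses. We apply this scheme to~\eqref{e-L}, with the operator $f\mapsto\max_{s\in S}f\circ s$. The new difficulty is that a super-eigenvector is now a convex function on $X$, and does not directly give a point. We show that, in the limit of zero mean payoff, its level sets have smaller rank than $X$. Our formula for the super-eigenvector is the one used for extremal norms by Rota and Strang~\cite{RS}. For a single nonexpansive map, a metric Collatz--Wielandt theorem is due to Gaubert and Vigeral~\cite{GV}.

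The qualitative problem was solved by Serre for trees~\cite{Serre} and by Parreau for linear groups over valued fields~\cite{Par03}. For finite dimensional cube complexes, it follows from the work of Sageev~\cite{Sageev}. Two-dimensional complexes are treated, under mild assumptions, in~\cite{NOP}, and buildings of types $\tilde A_2$ and $\tilde C_2$ in~\cite{SST}. The preprint~\cite{HO} addresses Helly graphs and, through them, buildings of classical types. Uniformly short hyperbolic elements were found in~\cite{GJN} for cube complexes of small dimension.

For general CAT(0) spaces, Izeki~\cite{Izeki} used harmonic maps to obtain invariant flats from random walks with zero drift. This is the result closest to Theorem~\ref{th-zero}; our proof uses neither harmonic maps nor inverses. Random walk methods have given fixed point theorems for torsion groups of subexponential growth~\cite{IK} and of bounded exponent~\cite{IJKW}. To our knowledge, the fixed point statement was open for general complexes of dimension at least three, and~\eqref{e-bochi} was open for general Euclidean buildings.

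The other steps adapt known ideas. Our closing argument combines the pigeonhole argument of Swenson~\cite{Swenson} with a selection of good times in the manner of Karlsson and Margulis~\cite{KM}. It is related to the vanishing of the drift for groups of bounded exponent in~\cite{IJKW}. For the use of Helly's theorem and of rescaled limits of actions in fixed point problems, see~\cite{Farb} and~\cite{Shalom}, respectively.

\subsection{Organization}
Section~\ref{sec-prelim} collects the facts we quote and introduces the Shapley operator. Section~\ref{sec-zero} deals with zero mean payoff. Section~\ref{sec-main} deals with positive mean payoff and proves the central theorem. Section~\ref{sec-poly} specializes it to buildings and complexes, and Section~\ref{sec-elliptic} derives the fixed point statements.

\section{Preliminaries}\label{sec-prelim}
\subsection{Hadamard spaces}
A \emph{Hadamard space} is a non-empty complete CAT(0) space. We use the following standard properties, see~\cite[Part~II]{BH}.

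The distance between two affinely parametrized geodesics is a convex function of the parameter. If $m$ is the midpoint of $[y,z]$, then
\begin{equation}\label{e-mid}
d(x,m)^2\le\tfrac12d(x,y)^2+\tfrac12d(x,z)^2-\tfrac14d(y,z)^2 .
\end{equation}
Consequently, the squared diagonals of a quadrilateral sum to at most the sum of its squared sides. The projection onto a non-empty closed convex set $C$ is nonexpansive, and the projection $p$ of $x$ satisfies
\begin{equation}\label{e-proj}
d(x,y)^2\ge d(x,p)^2+d(p,y)^2\qquad\text{for all }y\in C.
\end{equation}
A non-empty bounded set has a unique circumcenter. The union of the lines parallel to a given geodesic line is convex and isometric to a product $Y\times\R$, where $Y$ is CAT(0) and these lines are the sets $\{y\}\times\R$. Finally, every isometry satisfies (see also~\cite{GV})
\begin{equation}\label{e-tau}
\tau(g)=\inf_{y\in X}d(y,gy).
\end{equation}
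An isometry is \emph{hyperbolic} if this infimum is positive and attained.

The \emph{dimension} of $X$ is the supremum of the covering dimensions of its compact subsets. This is the geometric dimension of Kleiner~\cite{Kleiner}. For Euclidean buildings and for complexes with finitely many shapes, it is the usual dimension.

\begin{theorem}[\cite{Ivanov} for (i), \cite{CL} for (ii) and (iii)]\label{th-dim}
Let $X$ be a Hadamard space of dimension at most $r$, where $1\le r<\infty$.
\begin{enumerate}
\item[(i)] Finitely many closed convex sets have a common point if every subfamily of at most $r+1$ of them has one.
\item[(ii)] A set of diameter $D$ has circumradius at most $D\sqrt{r/(2r+2)}$.
\item[(iii)] If a downward directed family of non-empty closed convex sets has empty intersection, then their visual boundaries have a common point.
\end{enumerate}
\end{theorem}

\subsection{Ultralimits and flat rank}
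Fix a non-principal ultrafilter $\omega$ on the positive integers. The ultralimit $\lim_\omega(X_n,o_n)$ of pointed Hadamard spaces is a Hadamard space, and its geodesic segments are limits of geodesic segments~\cite{BH}. Isometric embeddings $s_n:X_n\to X_n$ with $d(o_n,s_no_n)$ bounded induce an isometric embedding of the ultralimit into itself, which is onto if the $s_n$ are. If a finite family $S$ arises in this way from families $S_n$, then
\begin{equation}\label{e-Llimit}
L(S)\ge\lim\nolimits_\omega L(S_n),
\end{equation}
because $L(S,x)=\lim_\omega L(S_n,x_n)$ for every point $x=(x_n)$.

We write $Y\prec X$ if, for every $\varepsilon>0$, every finite subset of $Y$ admits a map to $X$ that changes distances by at most $\varepsilon$. This relation is transitive. It holds when $Y$ is a subset of $X$ or an ultralimit $\lim_\omega(X,o_n)$. The \emph{flat rank} of $X$ is
\[
\rk X:=\sup\{m\ge0\mid\R^m\prec X\},
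\]
where $\R^m$ has the Euclidean metric. Note that $Y\times[0,\infty)\prec X$ implies $\rk Y+1\le\rk X$, since any finite subset of $\R^{m+1}$ can be translated into a half-space.

\begin{lemma}\label{lem-rank}
An ultralimit $X$ of Hadamard spaces of dimension at most $r$ satisfies $\rk X\le r$.
\end{lemma}
\begin{proof}
Suppose that $\R^{r+1}\prec X$. Exhausting a countable dense subset of $\R^{r+1}$ by finite sets, we obtain an isometric copy $E$ of $\R^{r+1}$ in some ultralimit $Z=\lim_\omega(X,o_n)$. For finite sets, the bound of Theorem~\ref{th-dim}(ii) passes to ultralimits, so it holds in $Z$. By projection, it holds in $E$. The $r+2$ vertices of a regular simplex violate it.
\end{proof}

\subsection{The Shapley operator of a family of isometric embeddings}
Our induction will pass to subsets that $S$ maps into themselves, but not onto themselves. So, until the end of Section~\ref{sec-zero}, $S$ is a finite family of \emph{isometric embeddings} of a Hadamard space $X$ into itself. The definitions of $L(S)$ and $\ell(S)$ are unchanged, and $S^0$ consists of the identity.

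Fix $o\in X$ and let $u:=d(o,\cdot)$. Let $\mathcal K$ be the set of convex $1$-Lipschitz functions $f:X\to\R$ such that $f-u$ is bounded. It is stable under finite maxima and under the addition of constants. The map
\[
T:\mathcal K\to\mathcal K,\qquad Tf(x):=\max_{s\in S}f(sx)
\]
preserves the order and commutes with the addition of constants. It is the Shapley operator of the one-player game in which the player applies elements of $S$ in order to move away from $o$. Since $T^ku(o)=L(S^k,o)$, the mean payoff of this game is $\ell(S)$.

\begin{proposition}[Collatz--Wielandt formula]\label{prop-cw}
We have
\[
\ell(S)=\inf\{\mu\in\R\mid\exists F\in\mathcal K,\ TF\le\mu+F\}.
\]
For $\mu>\ell(S)$, a solution of $TF\le\mu+F$ is given by
\begin{equation}\label{e-F}
F_\mu(x):=\max_{k\ge0}\ \max_{g\in S^k}\ \bigl(d(o,gx)-k\mu\bigr).
\end{equation}
\end{proposition}
\begin{proof}
If $TF\le\mu+F$, then $T^kF\le k\mu+F$. As $F-u$ is bounded, this gives $\ell(S)\le\mu$.

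If $\mu>\ell(S)$, then $T^ku(x)-k\mu\to-\infty$, so the maximum in~\eqref{e-F} exists. The function $F_\mu$ is convex and $1$-Lipschitz, and $u\le F_\mu\le u+F_\mu(o)$. Finally, $TF_\mu=\sup_{k\ge0}(T^{k+1}u-k\mu)\le\mu+F_\mu$.
\end{proof}

\section{Families with zero mean payoff}\label{sec-zero}
\begin{theorem}\label{th-zero}
Let $X$ be a Hadamard space of finite flat rank, and let $S$ be a finite family of isometric embeddings of $X$ into itself. If $\ell(S)=0$, then $L(S)=0$.
\end{theorem}

The proof relies on three lemmas. The first one handles bounded orbits.

\begin{lemma}\label{lem-bounded}
If the orbit $O:=\bigcup_{k\ge0}S^ko$ is bounded, then $S$ has a common fixed point.
\end{lemma}
\begin{proof}
Let $c$ and $R$ be the circumcenter and circumradius of $O$, and let $s\in S$. The set $sX$ is closed and convex. Projecting onto it shows that $sO$ has the same circumcenter and circumradius in $X$ as in $sX$, namely $sc$ and $R$. But $sO\subset O$ lies in the ball of center $c$ and radius $R$. By uniqueness, $sc=c$.
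\end{proof}

Suppose now that $\ell(S)=0$ and that $O$ is unbounded. Then $F_\mu$ is defined for all $\mu>0$, and $F_\mu(o)\to\infty$ as $\mu\to0$. On $X^\omega:=\lim_\omega(X,o)$, define
\begin{equation}\label{e-Flimit}
F(x):=\lim\nolimits_\omega\bigl(F_{1/n}(x_n)-F_{1/n}(o)\bigr),\qquad x=(x_n).
\end{equation}
This function is convex and $1$-Lipschitz. By Proposition~\ref{prop-cw}, it satisfies $F(sx)\le F(x)$ for all $s\in S$. We next show that its level sets are thin.

\begin{lemma}\label{lem-level}
If the function~\eqref{e-Flimit} is constant on a non-empty set $M\subset X^\omega$, then $\rk M+1\le\rk X$.
\end{lemma}
\begin{proof}
Suppose that $\R^m\prec M$. Let $Q_1\subset Q_2\subset\cdots$ be finite subsets of $\R^m$ that contain $0$ and have dense union. For each $j$, map $Q_j$ to $M$ with error at most $1/j$, represent the image points by sequences, and evaluate these sequences at a suitable common index. This gives a map $\varphi_j:Q_j\to X$ that changes distances by at most $2/j$, and a number $\mu_j>0$, such that
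\[
F_{\mu_j}(\varphi_j(0))\ge j,\qquad
F_{\mu_j}(\varphi_j(q))\le F_{\mu_j}(\varphi_j(0))+1/j\quad\text{for all }q\in Q_j.
\]
Choose $k_j$ and $g_j\in S^{k_j}$ attaining the maximum~\eqref{e-F} for $F_{\mu_j}(\varphi_j(0))$. The map $\psi_j:=g_j\circ\varphi_j$ also changes distances by at most $2/j$. It satisfies $d(o,\psi_j(0))\ge j$ and
\begin{equation}\label{e-far}
d(o,\psi_j(q))\le F_{\mu_j}(\varphi_j(q))+k_j\mu_j\le d(o,\psi_j(0))+1/j .
\end{equation}

Let $Z:=\lim_\omega(X,\psi_j(0))$. The maps $\psi_j$ induce an isometric embedding of $\R^m$ in $Z$, whose image $E$ is closed and convex. The function
\[
b(z):=\lim\nolimits_\omega\bigl(d(o,z_j)-d(o,\psi_j(0))\bigr)
\]
is convex and $1$-Lipschitz on $Z$. It vanishes at the origin of $E$, and it is nonpositive on $E$ by~\eqref{e-far}. A convex function on $\R^m$ that attains its maximum is constant, so $b=0$ on $E$.

For $z=(z_j)\in E$, the lengths of the segments $[z_j,o]$ tend to infinity. These segments converge to a unit speed ray $\gamma_z$ starting at $z$, with $b(\gamma_z(t))=-t$. Let $z,z'\in E$ and $D:=d(z,z')$. The segments $[z_j,o]$ and $[z'_j,o]$ have a common endpoint, and the ratio of their lengths tends to $1$. So convexity gives $d(\gamma_z(t),\gamma_{z'}(t))\le D$. On the other hand, $\dist(\gamma_z(t),E)\ge t$ because $b$ is $1$-Lipschitz. Thus $z$ is the projection of $\gamma_z(t)$ onto $E$, and likewise for $z'$. As the projection is nonexpansive, $d(\gamma_z(t),\gamma_{z'}(t))=D$ for all $t\ge0$.

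Let $0\le t'<t$. The point $\gamma_z(t)$ is the projection of $\gamma_z(t')$ onto the convex set $\{b\le-t\}$, which contains $\gamma_{z'}(t)$. By~\eqref{e-proj},
\[
d(\gamma_z(t'),\gamma_{z'}(t))^2\ge D^2+(t-t')^2 .
\]
The same holds with $z$ and $z'$ exchanged. These two distances are the diagonals of a quadrilateral whose squared sides sum to $2D^2+2(t-t')^2$, so both inequalities are equalities. Hence $(z,t)\mapsto\gamma_z(t)$ embeds $E\times[0,\infty)$ isometrically in $Z$. Since $Z\prec X$, we get $m+1\le\rk X$.
\end{proof}

The last lemma will be used when $F$ has no minimum. A subscript indicates the space on which $S$ acts.

\begin{lemma}\label{lem-escape}
Let $S$ act by isometric embeddings on a Hadamard space $V$, with $\ell_V(S)=0$. Let $C_1\supset C_2\supset\cdots$ be non-empty closed convex sets with empty intersection, such that $sC_n\subset C_n$ for all $s\in S$ and all $n$. Then $S$ acts by isometric embeddings on a Hadamard space $Y$ such that
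\[
Y\times\R\prec V,\qquad\ell_Y(S)=0,\qquad L_Y(S)\ge L_V(S).
\]
\end{lemma}
\begin{proof}
Fix $v\in V$. Let $p_n$ be its projection onto $C_n$, and put $R_n:=d(v,p_n)$ and $D:=L(S,v)$. By~\eqref{e-proj}, $d(p_n,p_m)^2\le R_m^2-R_n^2$ for $m\ge n$. If $(R_n)$ were bounded, $(p_n)$ would converge to a point of $\bigcap_nC_n$. Hence $R_n\to\infty$, and we may assume that $R_n\ge1$. For $s\in S$, we have $sp_n\in C_n$ and $d(v,sp_n)\le D+R_n$. Using~\eqref{e-proj} again,
\[
L(S,p_n)^2\le2DR_n+D^2 .
\]
Let $\sigma_n$ be the unit speed parametrization of $[v,p_n]$ for which $d(v,\sigma_n(0))=R_n^{1/4}$. Fix $t\in\R$ and $g\in S^k$. Since $d(p_n,gp_n)\le kL(S,p_n)$, convexity gives, for large $n$,
\[
d(\sigma_n(t),g\sigma_n(t))\le d(v,gv)+\frac{R_n^{1/4}+t}{R_n}\,k\sqrt{2DR_n+D^2}.
\]
The last term tends to $0$. Therefore $S$ acts on $Z:=\lim_\omega(V,\sigma_n(0))$, and the $\sigma_n$ converge to a line $\sigma$ such that $d(\sigma(t),g\sigma(t))\le d(v,gv)$ for all $t$ and $g$. In particular $\ell_Z(S)=0$. Also, $L_Z(S)\ge L_V(S)$ by~\eqref{e-Llimit}.

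Each $s\in S$ maps $\sigma$, and hence every line parallel to $\sigma$, to a line parallel to $\sigma$ with the same orientation. On the union $Y\times\R$ of these lines, it thus has the form $s(y,t)=(s_Yy,\,t+\beta_s(y))$. We have
\[
d(y,y')^2+t^2=d(s_Yy,s_Yy')^2+(t+\beta_s(y)-\beta_s(y'))^2\qquad\text{for all }t\in\R .
\]
So $\beta_s$ is constant and $s_Y$ is an isometric embedding. Considering the powers of $s$, we get $|\beta_s|\le\ell_Z(S)=0$. Hence $S$ maps $Y\times\{0\}$ into itself. The closure of this convex set in $Z$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-zero}]
Suppose that there is a pair $(X,S)$ with $\ell(S)=0$ and $L(S)>0$, and choose one for which $\rk X$ is minimal. By Lemma~\ref{lem-bounded}, the orbit of $o$ is unbounded, so we may consider the function $F$ of~\eqref{e-Flimit}. On $X^\omega$, we still have $\ell(S)=0$, and $L(S)>0$ by~\eqref{e-Llimit}. The sublevel sets of $F$ are closed and convex, and $S$ maps each of them into itself.

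If $F$ attains its infimum, then the set $M$ of its minimizers is a Hadamard space with $\ell_M(S)=0$ and $L_M(S)>0$. By Lemma~\ref{lem-level}, $\rk M<\rk X$, a contradiction.

Otherwise, take real numbers $c_n$ strictly decreasing to $\inf F\in[-\infty,\infty)$. Apply Lemma~\ref{lem-escape} to $V=X^\omega$ and $C_n=\{F\le c_n\}$. We obtain a space $Y$ with $\ell_Y(S)=0$, $L_Y(S)>0$ and $Y\times\R\prec X^\omega\prec X$. Then $\rk Y<\rk X$, again a contradiction.
\end{proof}

\section{Short certificates for the joint displacement}\label{sec-main}
From now on, $S$ consists of bijective isometries. We first show that a long optimal play contains a block of moves that can be repeated with little loss. No assumption on the dimension is needed here.

\begin{proposition}[Closing an optimal play]\label{prop-closing}
Let $S$ be a finite set of isometries of a Hadamard space $X$, with $\ell(S)>0$. Let $o\in X$, $k\ge2$ and $0<\varepsilon<1$. Then there are arbitrarily large $n$ and elements $g\in S^n$ such that
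\[
d(o,go)\ge(1-\varepsilon)\,n\,\ell(S),\qquad d(o,g^ko)>(k-1)\,d(o,go).
\]
\end{proposition}
\begin{proof}
Choose $0<\delta\le\min(\varepsilon,1/2)$ so small that $\theta:=2\delta+2\sqrt{2\delta}$ satisfies $k(k-1)\sqrt{2\theta}<1$. By subadditivity, $L(S^m,o)\ge m\ell(S)$ for all $m$. Fix any $m$ large enough that $m\ell(S)\ge(1-\delta/16)L(S^m,o)$, and rescale the metric so that $L(S^m,o)=1$. Put $A:=S^m$, and take an integer $M$ with $3M/4-1>|A|$. There are $a_1,\dots,a_M\in A$ such that the points $p_i:=a_1\cdots a_io$, with $p_0=o$, satisfy
\[
d(p_0,p_M)\ge(1-\delta/16)M,\qquad d(p_{i-1},p_i)\le1 .
\]

\emph{Step 1: good times.} For $1\le i\le M$, let
\[
e_i:=\bigl[1-d(p_0,p_i)+d(p_0,p_{i-1})\bigr]+\bigl[1-d(p_M,p_{i-1})+d(p_M,p_i)\bigr].
\]
Both brackets are nonnegative, and $\sum_ie_i=2M-2d(p_0,p_M)\le\delta M/8$. Call $i\in\{1,\dots,M-1\}$ \emph{good} if
\[
e_{i+1}+\dots+e_j\le\delta(j-i)\ \text{ for all }j>i,\qquad
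e_{j+1}+\dots+e_i\le\delta(i-j)\ \text{ for all }j<i.
\]
At most $M/8$ indices violate the first condition. Indeed, take the smallest such index $i$ and a corresponding $j$, discard $i,\dots,j-1$, and repeat. The sums used have disjoint index sets, and each exceeds $\delta$ times the number of indices discarded. The second condition is symmetric. So there are more than $|A|$ good indices, and two of them, $i<j$, satisfy $a_{i+1}=a_{j+1}$. Set
\[
g:=a_{i+1}\cdots a_j,\qquad n:=m(j-i),\qquad a:=d(o,go)=d(p_i,p_j).
\]

\emph{Step 2: directions at good times.} For every $h>i$, the second brackets give
\begin{equation}\label{e-good}
d(p_i,p_h)\ge d(p_M,p_i)-d(p_M,p_h)\ge(1-\delta)(h-i)\ge(1-\delta)\,d(p_i,p_h).
\end{equation}
Taking $h=j$ and using $m\ell(S)\le1$, we get $a\ge(1-\varepsilon)n\ell(S)$.

All the segments $[p_i,p_h]$ with $h>i$ have length at least $1/2$. Let $q_h$ be the point of $[p_i,p_h]$ at distance $1/2$ from $p_i$. Let $\alpha$ be the angle at $p_i$ in the Euclidean comparison triangle of $p_i,p_h,p_M$. In that triangle, $d(p_M,p_h)\ge d(p_M,p_i)-d(p_i,p_h)\cos\alpha$, so~\eqref{e-good} yields $\cos\alpha\ge1-\delta$. The CAT(0) inequality gives $d(q_h,q_M)\le\frac12\sqrt{2\delta}$. Hence $d(q_{i+1},q_j)\le\sqrt{2\delta}$.

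When $d(o,x)\ge1/2$, write $[x]$ for the point of $[o,x]$ at distance $1/2$ from $o$. Applying $(a_1\cdots a_i)^{-1}$ to the last inequality, and recalling that $a_{i+1}=a_{j+1}$, we obtain
\[
d([go],[a_{j+1}o])\le\sqrt{2\delta}.
\]
Now argue in the same way backwards from the good index $j$, with $p_0$ in place of $p_M$, and apply $(a_1\cdots a_j)^{-1}$. This gives
\[
d([g^{-1}o],[a_j^{-1}o])\le\sqrt{2\delta}.
\]
Since $e_j,e_{j+1}\le\delta$, we have $d(a_j^{-1}o,a_{j+1}o)=d(p_{j-1},p_{j+1})\ge2-2\delta$. The points $a_j^{-1}o$ and $a_{j+1}o$ are within distance $1$ of $o$, so $d([a_j^{-1}o],[a_{j+1}o])\ge1-2\delta$. Altogether, $d([g^{-1}o],[go])\ge1-\theta$. Both $g^{-1}o$ and $go$ are at distance $a$ from $o$, so convexity gives
\begin{equation}\label{e-two}
d(o,g^2o)=d(g^{-1}o,go)\ge2a(1-\theta).
\end{equation}

\emph{Step 3: higher powers.} By~\eqref{e-mid} and~\eqref{e-two}, each point $g^ho$ is within distance $a\sqrt{2\theta}$ of the midpoint of $[g^{h-1}o,g^{h+1}o]$. As $d(o,\cdot)$ is convex, the numbers $u_h:=d(o,g^ho)$ satisfy
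\[
u_{h+1}-u_h\ge u_h-u_{h-1}-2a\sqrt{2\theta}.
\]
Since $u_0=0$ and $u_1=a$, we conclude that $u_k\ge ka-k(k-1)a\sqrt{2\theta}>(k-1)a$. Finally, $n\ge m$, and $m$ can be taken arbitrarily large.
\end{proof}

The next observation removes the dependence on the cardinality of $S$.

\begin{lemma}[Witnesses]\label{lem-witness}
In a Hadamard space of dimension at most $r$, every finite set $S$ of isometries has a subset $S'$ with at most $r+1$ elements such that $L(S')=L(S)$.
\end{lemma}
\begin{proof}
Suppose that $t>L(S')$ for all such subsets $S'$. By Theorem~\ref{th-dim}(i), the closed convex sets $\{x\mid d(x,sx)\le t\}$, $s\in S$, have a common point. Hence $L(S)\le t$.
\end{proof}

\begin{theorem}[Short certificates]\label{th-main}
For all integers $r\ge1$ and $k\ge2$, there is an integer $N(r,k)$ with the following property. Let $S$ be a finite set of isometries of a Hadamard space $X$ of dimension at most $r$, with $L(S)>0$. Then there are $1\le n\le N(r,k)$, $g\in S^n$ and $x\in X$ such that
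\[
d(x,gx)\ge L(S),\qquad d(x,g^kx)>(k-1)\,d(x,gx).
\]
\end{theorem}
\begin{proof}
Suppose that, for every $N$, there is a pair $(X_N,S_N)$ for which no product of length at most $N$ has this property. By Lemma~\ref{lem-witness}, we may list $S_N$ as $s_{0,N},\dots,s_{r,N}$, with repetitions if necessary. Rescale so that $L(S_N)=1$, and choose $o_N$ with $L(S_N,o_N)\le2$.

We obtain a family $S=(s_0,\dots,s_r)$ of isometries of $(X,o):=\lim_\omega(X_N,o_N)$. By~\eqref{e-Llimit}, $L(S)\ge1$, and by Lemma~\ref{lem-rank}, $\rk X\le r$. Theorem~\ref{th-zero} shows that $\ell(S)>0$. Proposition~\ref{prop-closing} then gives a word $g$ in the letters $s_i$, of some length $n$, such that
\[
d(o,go)>1,\qquad d(o,g^ko)>(k-1)\,d(o,go).
\]
These inequalities are strict. So they hold at $o_N$, for the same word in the letters $s_{i,N}$, for $\omega$-almost all $N$. Any such $N\ge n$ gives a contradiction.
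\end{proof}

To deduce a Bochi-type inequality, it is now enough to control the powers of a single isometry.

\begin{corollary}\label{cor-bochi}
Let $X$ be a Hadamard space of dimension at most $r$, let $C\ge1$, and let $G$ be a group of isometries such that
\begin{equation}\label{e-rigid}
d(x,g^kx)\le C\bigl(k\tau(g)+d(x,gx)\bigr)\qquad\text{for all }g\in G,\ x\in X,\ k\ge1 .
\end{equation}
Then~\eqref{e-bochi} holds for all finite $S\subset G$, with $N=N(r,\lceil2C\rceil+2)$ and $c=1/(2CN)$.
\end{corollary}
\begin{proof}
We may assume that $L(S)>0$. Take $g$ and $x$ from Theorem~\ref{th-main}, with $k=\lceil2C\rceil+2$. Then $Ck\tau(g)\ge(k-1-C)\,d(x,gx)\ge kL(S)/2$.
\end{proof}

\section{Buildings and polyhedral complexes}\label{sec-poly}
\subsection{Euclidean buildings}
Let $X$ be a metrically complete Euclidean building of dimension $r$, possibly non-discrete~\cite{KL,Par00}. It is a Hadamard space with an atlas of isometric embeddings $\R^r\to X$, the \emph{charts}, whose images are the \emph{apartments}.

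Fix a finite group $W\subset O(r)$ containing the spherical Weyl group, and close the atlas under precomposition with $W\ltimes\R^r$. An \emph{automorphism} is an isometry that sends charts to charts. For a simplicial affine building with its complete atlas, one may take for $W$ the normalizer of the spherical Weyl group in $O(r)$. All simplicial isometries are then automorphisms, whether or not they preserve types.

We need only two properties of buildings~\cite{Par00}:
\begin{enumerate}
\item[(B1)] The transition map between two charts is the restriction of an element of $W\ltimes\R^r$.
\item[(B2)] Any two germs of Weyl chambers, based at arbitrary points, lie in a common apartment.
\end{enumerate}

\begin{theorem}\label{th-building}
There are $N$ and $c>0$, depending only on $W\subset O(r)$, such that every finite set $S$ of automorphisms of $X$ satisfies
\[
c\,L(S)\le\lambda_N(S)\le\sup_{n\ge1}\lambda_n(S)=\ell(S)\le L(S).
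\]
Moreover, if $L(S)=0$, then $S$ has a common fixed point.
\end{theorem}

We prove this by measuring displacements in a polyhedral norm, so that they become tropical polynomials on each apartment. Given $0<\eta\le1$, choose a finite set $\Phi$ of unit vectors, invariant under $W$ and under change of sign, such that the norm $\|v\|:=\max_{\phi\in\Phi}\langle\phi,v\rangle$ satisfies $\|v\|\le|v|\le(1+\eta)\|v\|$. By (B1) and (B2), we can define $d_\Phi(x,y)$ as the $\|\cdot\|$-distance between $x$ and $y$ in any chart containing both. Then $d_\Phi\le d\le(1+\eta)d_\Phi$. Put
\[
f_S(x):=\max_{s\in S}d_\Phi(x,sx).
\]
The following estimate should be compared with Parreau's study of a single isometry~\cite{Par00}.

\begin{lemma}\label{lem-hoffman}
There is a constant $H$, depending only on $\Phi$, such that for every finite set $S$ of automorphisms and all $x,y\in X$, there is $z\in X$ with $f_S(z)\le f_S(y)$ and $d(x,z)\le Hf_S(x)$.
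\end{lemma}
\begin{proof}
We first check that $d_\Phi$ is a convex metric. Let $p,q,q'\in X$. By (B2) and compactness, $[q,q']$ can be cut into finitely many segments, each lying in an apartment that contains $p$. Along each of them, $d_\Phi(p,\cdot)$ varies by at most the $d_\Phi$-length of the segment. Summing gives the triangle inequality.

Let $m(\cdot,\cdot)$ denote the midpoint. The map $m(p,\cdot)$ halves the $d_\Phi$-length of each of these segments, so $d_\Phi(m(p,q),m(p,q'))\le d_\Phi(q,q')/2$. Applying this twice gives
\[
d_\Phi(m(p,q),m(p',q'))\le\tfrac12d_\Phi(q,q')+\tfrac12d_\Phi(p,p').
\]
By continuity, $f_S$ is convex.

Let $\iota$ be a chart whose image contains $x$ and $y$, and let $s\in S$ and $v_0\in\R^r$. Apply (B2) to the finitely many pairs formed by a chamber germ of $\iota(\R^r)$ at $\iota(v_0)$ and a chamber germ of $s\iota(\R^r)$ at $s\iota(v_0)$. By (B1), a neighborhood of $v_0$ is covered by finitely many closed sets, on each of which $d_\Phi(\iota(v),s\iota(v))$ has the form $\|wv-w'v+b\|$, with $w,w'\in W$ and $b\in\R^r$.

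Hence, on a dense open set, $f_S\circ\iota$ is locally affine, with gradient in the finite set $\Psi:=\Phi-\Phi$. Being convex, it is the supremum of its tangent affine functions at these points. Therefore
\[
f_S(\iota(v))=\max_{\psi\in\Psi}\bigl(c_\psi+\langle\psi,v\rangle\bigr)\qquad\text{for some }c_\psi\in\R\cup\{-\infty\}.
\]
Hoffman's theorem~\cite{Hoffman} states that the distance from a point to the solution set of a feasible system of linear inequalities is at most a constant times the largest violation. The constant depends only on the matrix of the system. Let $H$ be the largest of these constants for the matrices whose rows form a subset of $\Psi$. The system $f_S(\iota(v))\le f_S(y)$ is feasible, and its largest violation at $\iota^{-1}(x)$ is at most $f_S(x)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-building}]
Let $g$ be an automorphism and $x,y\in X$. Take $z$ from Lemma~\ref{lem-hoffman}, applied to $\{g\}$. Then
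\[
d(x,g^kx)\le2d(x,z)+k\,d(z,gz)\le2H\,d(x,gx)+(1+\eta)k\,d(y,gy).
\]
Taking the infimum over $y$ and using~\eqref{e-tau}, we get
\begin{equation}\label{e-powers}
d(x,g^kx)\le(1+\eta)k\tau(g)+2H\,d(x,gx).
\end{equation}
With $\eta=1$, this is a bound of the form~\eqref{e-rigid}, and Corollary~\ref{cor-bochi} gives the first inequality.

For the Berger--Wang identity, we may assume that $\ell(S)>0$. Fix $\eta$, take $k>2H+1$, and apply~\eqref{e-powers} at $x=o$ to the element $g\in S^n$ of Proposition~\ref{prop-closing}. We obtain
\[
\frac{\tau(g)}n\ge\frac{k-1-2H}{(1+\eta)k}\,(1-\varepsilon)\,\ell(S).
\]
Now let $k\to\infty$ and $\varepsilon\to0$, and then let $\eta\to0$.

Finally, suppose that $L(S)=0$ and that $x_0$ is not a common fixed point. Since $\inf f_S=0$, Lemma~\ref{lem-hoffman} yields inductively points $x_i$ with $f_S(x_i)\le2^{-i}f_S(x_0)$ and $d(x_i,x_{i+1})\le Hf_S(x_i)$. They converge to a common fixed point.
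\end{proof}

\subsection{Complexes with finitely many shapes}
Let $\Sigma$ be a finite set of Euclidean polytopes. A \emph{$\Sigma$-complex} is a connected piecewise Euclidean complex whose cells are isometric to members of $\Sigma$. Its length metric is complete~\cite[Chapter~I.7]{BH}. An \emph{automorphism} is an isometry that permutes the cells. Bridson~\cite{Bridson} showed that every automorphism of a CAT(0) $\Sigma$-complex is elliptic or hyperbolic.

\begin{theorem}\label{th-shapes}
There is an integer $N$, depending only on $\Sigma$, with the following property. For every finite set $S$ of automorphisms of a CAT(0) $\Sigma$-complex $X$, either $S$ has a common fixed point, or $S^n$ contains a hyperbolic element for some $n\le N$.
\end{theorem}
\begin{proof}
Let $r\ge1$ bound the dimensions of the polytopes of $\Sigma$. After two barycentric subdivisions, $X$ is simplicial. Label each vertex by the dimension of the cell of the first subdivision of which it is the barycenter. Automorphisms preserve the labels, and the vertices of a simplex have distinct labels.

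There are constants $\Delta$ and $\Lambda$, depending only on $\Sigma$, such that all simplices have diameter at most $\Delta$ and all barycentric coordinate functions $\beta_v:X\to[0,1]$ are $\Lambda$-Lipschitz. Let $g$ be an automorphism and $v$ a vertex with $gv\ne v$. If $\beta_v(y)>0$, then $\beta_{gv}(y)=0$, because $v$ and $gv$ have the same label. On the other hand, $\beta_{gv}(gy)=\beta_v(y)$. Thus
\begin{equation}\label{e-bary}
gv\ne v\quad\Longrightarrow\quad\beta_v(y)\le\Lambda\,d(y,gy)\ \text{ for all }y\in X.
\end{equation}
Put $\varepsilon_0:=1/((r+1)\Lambda)$. If $L(S,y)<\varepsilon_0$, then by~\eqref{e-bary} a vertex with $\beta_v(y)\ge1/(r+1)$ is fixed by $S$. So we may assume that $L(S)\ge\varepsilon_0$.

We claim that every elliptic automorphism $g$ satisfies
\begin{equation}\label{e-fix}
\dist(x,\Fix g)\le K\,d(x,gx)\quad\text{for all }x\in X,\qquad\text{where }K:=\Delta/\varepsilon_0 .
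\end{equation}
Suppose first that $d(x,gx)<\varepsilon_0$. By~\eqref{e-bary}, the barycentric coordinates of $x$ at the vertices moved by $g$ have sum at most $d(x,gx)/\varepsilon_0<1$. The other vertices of the simplex carrying $x$ span a face that is fixed pointwise. This face is within distance $Kd(x,gx)$ of $x$, which proves~\eqref{e-fix} in this case.

In general, let $p$ be the projection of $x$ onto $\Fix g$. Let $y\in[p,x]$ satisfy $d(p,y)=t\,d(p,x)$, with $t>0$ small. Then $\dist(y,\Fix g)=t\,d(p,x)$, and $d(y,gy)\le t\,d(x,gx)$ by convexity. The first case, applied to $y$, gives~\eqref{e-fix} for $x$.

By~\eqref{e-fix}, an elliptic automorphism satisfies $d(x,g^kx)\le2Kd(x,gx)$ for all $x$ and $k$. So the element given by Theorem~\ref{th-main}, with $k=\lceil2K\rceil+1$, is hyperbolic.
\end{proof}

\subsection{Cube complexes}
For cube complexes, we can also bound the translation length of the short product from below.

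\begin{theorem}\label{th-cube}
There are $N$ and $c>0$, depending only on $r$, such that $\lambda_N(S)\ge c\,L(S)$ for every finite set $S$ of automorphisms of a CAT(0) cube complex $X$ of dimension at most $r$.
\end{theorem}

Let $d_\infty$ be the length metric obtained by giving each cube the sup-norm, so that $d_\infty\le d\le\sqrt r\,d_\infty$. The space $(X,d_\infty)$ is injective~\cite{Bowditch}. Hence the tight spans of its finite subsets embed in $X$, and have dimension at most $r$. By a theorem of Dress~\cite[Theorem~9]{Dress}, see also~\cite{DL}, this implies the following tropical singularity of distance matrices.
\begin{enumerate}
\item[(D)] For every set $P$ of $2r+2$ points and every involution $\iota$ of $P$ without fixed points, there is a permutation $\kappa\ne\iota$ of $P$ such that $\sum_{z\in P}d_\infty(z,\kappa z)\ge\sum_{z\in P}d_\infty(z,\iota z)$.
\end{enumerate}

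\begin{proof}[Proof of Theorem~\ref{th-cube}]
Let $g$ be an automorphism and $x\in X$. Put $u_k:=d_\infty(x,g^kx)$, $a:=u_1$ and $\tau_\infty:=\lim_ku_k/k\le a$. We show that
\begin{equation}\label{e-cube}
u_k\le k\tau_\infty+2ra\qquad\text{for all }k\ge0.
\end{equation}
This gives~\eqref{e-rigid} with $C=2r\sqrt r$, so the theorem will follow from Corollary~\ref{cor-bochi}.

If $\tau_\infty=a$, then~\eqref{e-cube} follows from $u_k\le ka$. Otherwise, for all $t\in(\tau_\infty,a)$ outside a countable set, the sequence $(u_k-tk)_{k\ge0}$ has a unique maximizer $h$. It suffices to prove that $u_h\le2ra$. Indeed, we then have $u_k\le tk+2ra$ for all $k$, and we can let $t$ decrease to $\tau_\infty$.

Suppose that $u_h>2ra$, so that $h>2r$. For $0\le i\le r$, consider the points $y_i:=g^ix$ and $z_i:=g^{h+i}x$, with potentials
\[
\pi(y_i):=u_h/2-ti,\qquad\pi(z_i):=u_h/2+ti.
\]
By the choice of $h$,
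\[
d_\infty(y_i,z_j)=u_{h+j-i}\le\pi(y_i)+\pi(z_j),
\]
with equality exactly when $i=j$. Moreover, since $t<a$ and $u_h>2ra$,
\[
d_\infty(y_i,y_j)\le a|i-j|<\pi(y_i)+\pi(y_j),\qquad
d_\infty(z_i,z_j)\le a|i-j|<\pi(z_i)+\pi(z_j).
\]
The $2r+2$ points are distinct. Indeed, $d_\infty(y_i,z_j)\ge u_h-ra>0$, and an orbit of period at most $r$ would have $u_h\le ra$.

Thus, for every permutation $\kappa$ of these points, $\sum_zd_\infty(z,\kappa z)\le2\sum_z\pi(z)$. Equality holds if and only if $\kappa$ exchanges $y_i$ and $z_i$ for all $i$. This contradicts~(D).
\end{proof}

\section{Application: groups of elliptic automorphisms}\label{sec-elliptic}
\begin{corollary}\label{cor-elliptic}
Let $X$ be a complete Euclidean building, or a piecewise Euclidean CAT(0) complex with finitely many shapes. Let $G$ be a group acting on $X$ by elliptic automorphisms, for instance a torsion group of automorphisms. If $G$ is finitely generated, then it fixes a point of $X$. In general, it fixes a point of $X$ or of its visual boundary.
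\end{corollary}
\begin{proof}
Elements of finite order are elliptic by Lemma~\ref{lem-bounded}. If $G$ has a finite generating set $S$, then $\lambda_N(S)=0$ for all $N$, and Theorem~\ref{th-building} or Theorem~\ref{th-shapes} gives a fixed point.

In general, the fixed point sets of the finitely generated subgroups of $G$ form a downward directed family of non-empty closed convex sets. By Theorem~\ref{th-dim}(iii), these sets or their boundaries have a common point. Every element of $G$ fixes that point.
\end{proof}

The Davis realization of a building of finite rank, of any Coxeter type, is a piecewise Euclidean CAT(0) complex with finitely many shapes~\cite{Davis}. So Corollary~\ref{cor-elliptic} proves the conjecture of Marquis. Theorem~\ref{th-shapes} shows in addition that, for a finitely generated group of type-preserving automorphisms, it is enough to test products whose length is bounded in terms of the Coxeter system.

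\section{Concluding remarks}
The integer $N(r,k)$ of Theorem~\ref{th-main} comes from a compactness argument, and we have no explicit bound for it. For trees, products of length two are enough~\cite{Serre}. It would be interesting to know the optimal length for buildings and cube complexes.

For general complexes with finitely many shapes, we obtain a short hyperbolic product, but we do not show that its translation length is comparable to $L(S)$. The missing ingredient is an estimate such as~\eqref{e-rigid} for hyperbolic automorphisms. Nor do we prove the fixed point statement for general complexes with infinitely many shapes. Theorem~\ref{th-main} still applies to complete finite dimensional ones, but the constant in~\eqref{e-fix} need no longer be uniform.

Finally, Haettel and Osajda also state their conjecture for other notions of nonpositive curvature, such as systolic complexes. The super-eigenvectors~\eqref{e-F} exist in any metric space. We leave open whether Lemma~\ref{lem-level} and Proposition~\ref{prop-closing} have analogues in those settings.

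\end{document}
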